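\documentclass[a4paper,leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\HH{{\mathbb H^3}}
\newcommand\X{\mathcal X}
\newcommand\FF{\mathcal F}
\newcommand\BB{\mathcal B}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Binding and existence of Skyrmions of every degree\\
on hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study Skyrme's energy, with no potential term, for maps from hyperbolic three-space to the three-sphere. We prove that, for every value of the curvature, the infimum of the energy is attained in \emph{every} topological degree, and that all the strict binding inequalities hold. No symmetry and no regularity are assumed. The proof shows that all minimizers of nonzero degree approach the vacuum at exactly the same exponential rate, so that any two of them can be oriented to attract each other.
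\end{abstract}

\noindent{\small Keywords: Skyrme model, hyperbolic space, minimization, concentration-compactness, unique continuation.}

\section{Introduction}

This paper deals with the existence of minimizers for the Skyrme energy
\begin{equation}\label{energy}
E(u)=\int_\HH F(du),\qquad F(A)=|A|^2+\lambda|\Lambda^2A|^2,
\end{equation}
among maps $u:\HH\to S^3$ with a prescribed \emph{degree}
\[
\deg u=\frac1{2\pi^2}\int_\HH\det du .
\]
Here $\HH$ is the hyperbolic space of curvature $-1$, $S^3\subset\R^4$ is the group of unit quaternions, and $\Lambda^2A$ is the matrix of the $2\times2$ minors of $A$. The constant $\lambda>0$ is arbitrary: by scaling, the model with unit coupling and curvature $-\kappa^2$ corresponds to $\lambda=\kappa^2$. The admissible maps and the energy levels are
\begin{gather*}
\X=\{u:\HH\to S^3\,:\ u-1\in H^1(\HH;\R^4),\ E(u)<\infty\},\\
I_k=\inf\{E(u)\,:\ u\in\X,\ \deg u=k\},\qquad k\in\Z .
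\end{gather*}
A \emph{Skyrmion of degree} $k\ne0$ is a map that attains $I_k$. In Skyrme's theory \cite{skyrme} it describes a nucleus of baryon number $k$.

Whether Skyrmions of every degree exist is an old question. In Euclidean space, Esteban \cite{esteban} reduced it to the \emph{strict binding inequalities}
\begin{equation}\label{binding}
I_{k+l}<I_k+I_l,\qquad k,l\neq0,
\end{equation}
and existence was obtained in degree $\pm1$ (see \cite{esteban,em,ly}). The closest approach to \eqref{binding} is that of Manton, Schroers and Singer \cite{mss} (see also \cite{schroers}), who developed an unpublished idea of Castillejo and Kugler. They proved that two distant Skyrmions attract each other under two hypotheses. The first is that the minimizers have H\"older continuous and decaying derivatives, which the variational method does not provide. The second is that the orders of their leading multipoles differ by at most two.

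Our purpose is to solve the problem on hyperbolic space, with no hypothesis of either kind. We prove (Theorem~\ref{main}) that
\begin{quote}
\emph{for every $\lambda>0$ and every $k\in\Z$ the infimum $I_k$ is attained, the inequalities \eqref{binding} hold, and minimizing sequences are compact up to isometries.}
\end{quote}
The Euclidean problem for \eqref{energy} is not settled by our method (see Remark~\ref{flat}).

The geometry enters as follows. On $\HH$ all the multipoles decay at the same rate, and together they form a function $a_u$ on the sphere at infinity: a Skyrmion behaves like $1+e^{-2\varrho}a_u$, where $\varrho$ is the distance from a fixed point. We show that $a_u$ cannot vanish on an open set (Theorem~\ref{tail}). If two Skyrmions $u,v$ are placed at a large distance $R$ along a geodesic with endpoints $\omega_\pm$, their interaction energy is
\[
-4\pi\, a_u(\omega_+)\cdot a_v(\omega_-)\,e^{-2R}+o(e^{-2R})
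\]
(Proposition~\ref{attraction}), and rotations make it negative.

Most of the work goes into proving that a minimizer has a tail at all. The integrand $F$ is not convex, it has quadratic growth from below and quartic growth from above, and maps in $\X$ may be discontinuous. We first construct cut-offs which replace a map on a two-sphere by a map that factors through a \emph{metric tree}, and then retract the tree at no cost in quartic energy (Proposition~\ref{cut}). This gives regularity where the mean energy is small (Proposition~\ref{epsreg}), in particular near infinity. A minimizer might still be constant outside a compact set bounded by singular points, and this is excluded in Theorem~\ref{ucp}.

\medskip

Hyperbolic Skyrmions were approximated by instanton holonomies in \cite{ms}. Atiyah and Sutcliffe \cite{as} related them to Euclidean Skyrmions with massive pions, and Winyard \cite{winyard} computed them numerically in degrees $1$ to $8$ and $32$. We know of no previous existence theorem on $\HH$ without symmetry assumptions. For closed three-manifolds, where nothing can escape to infinity, see \cite{ak}. As for the methods, we use the concentration-compactness principle \cite{lions}, Skyrme's product ansatz as in \cite{mss}, and the blow-up approach to partial regularity \cite{eg} (see \cite{fh} for polyconvex integrands). Our cut-off plays the role of Luckhaus' lemma \cite{luckhaus}, and it rests on Gromov's idea of collapsing the components of distance spheres (see \cite[Appendix~1]{gromov}, and also \cite{balacheff}). Unique continuation from the sphere at infinity for linear equations goes back to \cite{mazzeo}.

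\section{Cutting maps along spheres}

In this section we construct the cut-offs used throughout the paper. We write
\[
\Lambda^2(A+B)=\Lambda^2A+A\wedge B+\Lambda^2B,
\]
where $A\wedge B$ is bilinear. The energy of $u$ in $U\subset\HH$ is $E(u,U)$. For an $\R^4$-valued map $y$ on a Euclidean domain or on a cylinder $U$ we set $\FF(y,U)=\int_UF(\nabla y)$. Euclidean balls centered at the origin are denoted by $B_\rho$, and geodesic balls centered at a fixed point $o\in\HH$ by $\BB_R$. Constants may depend on $\lambda$.

\begin{remark}[Elementary bounds]
In terms of singular values one checks that $F(du)\ge6\sqrt\lambda\,|\det du|$ and $|\det du|^{4/3}\le|\Lambda^2du|^2$. In particular, we have Faddeev's bound
\begin{equation}\label{faddeev}
\frac1{2\pi^2}\int_U|\det du|\le \frac{E(u,U)}{c_\lambda},\qquad c_\lambda=12\pi^2\sqrt\lambda,
\end{equation}
so that $I_k\ge c_\lambda|k|$. Moreover $\|u-1\|_{L^2}\le\|du\|_{L^2}$ for $u\in\X$, since the spectrum of $-\Delta$ on $\HH$ starts at $1$.
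\end{remark}

In the next two statements $\Sigma\subset\R^3$ is a round sphere of radius at least $1/4$, and the constants do \emph{not} depend on the radius.

\begin{lemma}\label{tree}
Let $z\in H^1(\Sigma;\R^4)$ take values in a closed set $K$, and let
\[
L=\int_\Sigma|\nabla z|,\qquad\sigma^2=\int_\Sigma|\Lambda^2\nabla z| .
\]
There is a map $G=G(x,\tau)\in H^1(\Sigma\times(0,1);\R^4)$ with $\Lambda^2\nabla G=0$, such that $G(\cdot,0)$ is a constant $c$, $g:=G(\cdot,1)$ belongs to $H^1(\Sigma)$, and
\begin{gather*}
\|\nabla_xG\|_{L^2}+\|\nabla g\|_{L^2}\le C\|\nabla z\|_{L^2},\\
\|\partial_\tau G\|_{L^2}+\|g-z\|_{L^2}+\|c-z\|_{L^2}\le CL .
\end{gather*}
Moreover, almost everywhere,
\[
\Lambda^2\nabla g=0,\quad|\nabla g\wedge\nabla z|\le C|\Lambda^2\nabla z|,\quad|g-z|\le C\sigma,\quad\dist(G,K)\le C\sigma .
\]
\end{lemma}

\begin{proof}
Assume first that $z$ is a smooth immersion into some $\R^N$. It induces on $\Sigma$ a metric $\gamma$ of area $\sigma^2$, with distance $d_\gamma$. For $x_0\in\Sigma$ the function $\rho=d_\gamma(x_0,\cdot)$ satisfies $|\nabla\rho|\le|\nabla z|$. Now $d_\gamma(x_0,x)$ is at most the integral of $|\nabla z|$ along the great circle through $x_0$ and $x$. Averaging over both points, we can choose $x_0$ so that the mean of $\rho$ is at most $L/(2R)$, where $R$ is the radius of $\Sigma$. The scale invariant Sobolev--Poincar\'e inequality in $W^{1,1}(\Sigma)$ then gives
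\begin{equation}\label{rho}
\|\rho\|_{L^2(\Sigma)}\le CL .
\end{equation}

By the coarea formula for $\gamma$, for every $j\ge1$ there is $s_j\in[2j\sigma,(2j+1)\sigma]$ such that $\mathcal H^1_\gamma(\{\rho=s_j\})\le\sigma$. We set $s_0=0$, so that $\sigma\le s_{j+1}-s_j\le3\sigma$. The set $\{\rho\le s_j\}$ is connected and the sphere is unicoherent, hence every component $D$ of $\{\rho>s_j\}$ has a connected boundary. Thus $\partial D$ has $\gamma$-diameter at most $\sigma$. Choose a point of $\partial D$ and call it $p_j(x)$ for all $x\in D$; also set $p_0=x_0$. A shortest path from a point $x\in\overline D$ to $x_0$ meets $\partial D$ after a length $\rho(x)-s_j$. Therefore
\begin{equation}\label{steps}
\begin{aligned}
d_\gamma(p_j(x),p_{j-1}(x))&\le4\sigma&&\text{if }\rho(x)>s_j,\ j\ge1,\\
d_\gamma(x,p_j(x))&\le4\sigma&&\text{if }s_j<\rho(x)\le s_{j+1}.
\end{aligned}
\end{equation}
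Let $\chi_j$ be equal to $0$ on $[0,s_j]$, to $1$ on $[s_{j+1},\infty)$, and affine in between. Define
\[
G(x,\tau)=z(x_0)+\sum_{j\ge1}\chi_j(\tau\rho(x))\,\bigl[z(p_j(x))-z(p_{j-1}(x))\bigr].
\]
The sum is finite. Its $j$-th bracket is locally constant on $\{\rho>s_j\}$, and the factor $\chi_j(\tau\rho)$ vanishes elsewhere. Hence $G$ is Lipschitz, and $\nabla G=\xi\otimes\nabla(\tau\rho)$ with $|\xi|\le4$.

It follows that the minors of $\nabla G$ and $\nabla g$ vanish, and that $|\nabla_xG|\le4|\nabla z|$. Since $|\partial_\tau G|\le4\rho$ and $|z(x_0)-z|\le\rho$, the other integral bounds follow from \eqref{rho}. By \eqref{steps}, $|g-z|\le8\sigma$ and $\dist(G,z(\Sigma))\le4\sigma$. Finally, $\rho$ is $1$-Lipschitz for $\gamma$, so the $2$-form $d\rho\wedge dz$ is bounded by the area form of $\gamma$. This gives $|\nabla g\wedge\nabla z|\le4|\Lambda^2\nabla z|$.

In general, let $z_n$ be mollifications of $z$. Then $z_n\to z$ in $H^1$ and, by the Poincar\'e inequality on small discs, $\dist(z_n,K)\to0$ uniformly (as in \cite{su}). We apply the construction to the embeddings $\tilde z_n=(z_n,x/n)$ into $\R^7$, take weak $H^1$ limits of $G_n$ and $g_n$, and project onto $\R^4$. The minors of $\nabla G_n$ and $\nabla g_n$ pass to the limit in the sense of distributions. The minors of $\nabla\tilde z_n$ converge strongly in $L^1$, while $\nabla g_n\wedge\nabla\tilde z_n$ converges weakly in $L^1$. Thus all the bounds are preserved.
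\end{proof}

\begin{proposition}[Cut-off]\label{cut}
Let $f\in H^1(\Sigma;\R^4)$ take values in a closed set $K\ni0$, and let $T,h>0$. Set
\[
P=\int_\Sigma F(\nabla f),\qquad \mu=\int_{\{|f|>T\}}\bigl(|\nabla f|+|\Lambda^2\nabla f|\bigr),
\]
and assume $P<\infty$. There is $y\in H^1(\Sigma\times(0,h);\R^4)$ with $y(\cdot,0)=0$, $y(\cdot,h)=f$ and
\begin{gather}
\FF(y,\Sigma\times(0,h))\le ChP+\frac Ch\Bigl(\|f\|_{L^2}^2+T^2\!\int_{\{|f|\le2T\}}\!|\nabla f|^2+\mu^2+\mu P\Bigr),\label{cost}\\
\dist(y,K)\le C\bigl(T+\sqrt\mu+\mu+\|f\|_{L^2}\bigr).\label{range}
\end{gather}
\end{proposition}

\begin{proof}
Let $z=\chi(|f|/T)f$, where $\chi$ is smooth, $0\le\chi\le1$, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. We apply Lemma~\ref{tree} to $z$ and to the closed $2T$-neighborhood of $K$, noting that $L+\sigma^2\le C\mu$. We join $0$ to $c$ linearly, $c$ to $g$ by means of $G$, then $g$ to $z$ and $z$ to $f$ linearly. Each of these four homotopies $Y(x,\tau)$, rescaled to an interval of length $h/4$, has energy at most
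\[
h\iint F(\nabla_xY)+\frac Ch\iint\Bigl(|\partial_\tau Y|^2+\sum_{i=1}^2|\partial_\tau Y\wedge\nabla_iY|^2\Bigr).
\]
The first integral is always bounded by $CP$. For the third homotopy this follows from the bounds on $\Lambda^2\nabla g$ and $\nabla g\wedge\nabla z$. For the fourth, $Y(\cdot,\tau)$ is a uniformly Lipschitz function of $f$. The second integral is bounded, in the four cases, by a constant times
\[
\|f\|_{L^2}^2+L^2,\qquad L^2,\qquad L^2+\sigma^2P,\qquad\|f\|_{L^2}^2+T^2\int_{\{|f|\le2T\}}|\nabla f|^2 .
\]
This proves \eqref{cost}. Since $|c|\le C(\|f\|_{L^2}+L)$, also \eqref{range} follows.
\end{proof}

We shall often use that, by the inequalities of Cauchy--Schwarz and Chebyshev,
\begin{equation}\label{cheb}
\mu\le CT^{-1}P^{1/2}\|f\|_{L^2}.
\end{equation}
When $\Sigma=\partial B_\rho$ and $h\le\rho/2$, we regard $y$ as a map on $B_\rho$ that vanishes on $B_{\rho-h}$. This only changes the constant in \eqref{cost}.

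\begin{corollary}\label{shell}
For every $\delta>0$ there is $\eta>0$ with the following property. If $R\ge1$ and $f\in H^1(\partial\BB_R;S^3)$ satisfies
\[
\int_{\partial\BB_R}\bigl(F(df)+|f-1|^2\bigr)\le\eta,
\]
then $f$ extends to each of the two adjacent shells of width $1/2$ as an $S^3$-valued map of energy at most $\delta$, equal to $1$ on the other boundary sphere.
\end{corollary}

\begin{proof}
The shells are uniformly bi-Lipschitz to $\Sigma\times(0,1/2)$, where $\Sigma$ has radius $\sinh R$. Apply Proposition~\ref{cut} to $f-1$, with $K=S^3-1$ and $T=\sqrt\eta$. By \eqref{cheb}, the right hand sides of \eqref{cost} and \eqref{range} tend to zero with $\eta$. We may therefore take $(1+y)/|1+y|$.
\end{proof}

Esteban and M\"uller \cite{em} proved that the degree integral of a map $\R^3\to S^3$ is an integer, as soon as the gradient and its $2\times2$ minors belong to $L^2$. We now transfer this fact to $\X$.

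\begin{lemma}\label{degree}
Every $u\in\X$ has integer degree, and
\begin{equation}\label{degformula}
\int_\HH\phi(u)\det du=\deg u\int_{S^3}\phi\qquad\forall\phi\in C^\infty(S^3).
\end{equation}
Moreover, $I_{k+l}\le I_k+I_l$ for all $k,l\in\Z$.
\end{lemma}

\begin{proof}
Applying Corollary~\ref{shell} on suitable spheres with radii $R_n\to\infty$, we obtain maps $u_n\in\X$ equal to $1$ outside a ball, such that $E(u_n)\to E(u)$. By \eqref{faddeev}, $\deg u_n\to\deg u$. Each $\deg u_n$ is an integer, by \cite{em} and a diffeomorphism $\HH\to\R^3$, hence so is $\deg u$. Subadditivity follows by placing two such truncated maps on disjoint balls.

It suffices to prove \eqref{degformula} when $\phi$ has zero mean, so that $\phi\,\mathrm{vol}_{S^3}=d\beta$ for a smooth $2$-form $\beta$. The forms $du^a\wedge du^b$ are closed and belong to $L^2$. By the product rule, $d(u^*\beta)=u^*d\beta$ in the sense of distributions. Since $|u^*\beta|\le C|du|^2$ is integrable, testing with cut-off functions gives $\int u^*d\beta=0$.
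\end{proof}

\section{Local properties of minimizers}

In this section and in the next one $u$ is a fixed Skyrmion, and constants may depend on $u$. We use the upper half-space model, with metric $p_3^{-2}|dp|^2$, and we denote by $Q(p,r)$ the Euclidean ball of center $p$ and radius $rp_3$. Fix $r_0\le1/2$ so small that $E(u,Q(p,r_0))<c_\lambda/2$ for every $p$. For $r\le r_0$ let
\[
v_{p,r}(X)=\frac{u(p+rp_3X)-1}r,\qquad X\in B_1 .
\]
This map takes values in $K_r=(S^3-1)/r$, and a change of variables gives
\begin{equation}\label{scaling}
E(u,Q(p,\rho r))=r^3\int_{B_\rho}\Bigl(\frac{|\nabla v_{p,r}|^2}{1+rX_3}+\lambda(1+rX_3)|\Lambda^2\nabla v_{p,r}|^2\Bigr)dX .
\end{equation}

\begin{lemma}\label{almost}
Let $v=v_{p,r}$ with $r\le r_0$, and let $\rho\le1$.
\begin{itemize}
\item[(i)] If $y\in H^1(B_\rho;\R^4)$ equals $v$ on $\partial B_\rho$, and $r\dist(y,K_r)\le\delta\le1/2$, then
\[
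\FF(v,B_\rho)\le\bigl(1+C(r+\delta)\bigr)\FF(y,B_\rho).
\]
\item[(ii)] Let $\zeta\in C^1(B_\rho\times\R^4;\R^4)$ be bounded together with its derivatives, and vanish for $X$ near $\partial B_\rho$. Then, for $r$ small depending on $\zeta$,
\[
\Bigl|\int_{B_\rho}DF(\nabla v)\cdot\nabla[\zeta(X,v)]\Bigr|\le C_\zeta\sqrt r\,\bigl(1+\FF(v,B_\rho)\bigr).
\]
\end{itemize}
\end{lemma}

\begin{proof}
\emph{(i)} Replace $u$ in $Q(p,\rho r)$ by the map corresponding to $(1+ry)/|1+ry|$. If the energy decreased, the degree would change by less than $1$, by \eqref{faddeev} and the choice of $r_0$. The degree would then be unchanged, contrary to minimality. So the energy does not decrease, and the claim follows from \eqref{scaling}.

\emph{(ii)} The function $s\mapsto\FF(v+s\zeta(X,v),B_\rho)$ is a polynomial whose coefficients are bounded by $C_\zeta(1+\FF(v,B_\rho))$. Apply (i) with $s=\pm\sqrt r$.
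\end{proof}

\begin{proposition}[Small energy regularity]\label{epsreg}
There is $\eps_0\in(0,r_0)$ such that, if $r\le\eps_0$ and $\FF(v_{p,r},B_1)\le\eps_0$, then $v_{p,r}$ is real analytic in $B_{1/4}$ and $\|\nabla v_{p,r}\|_{C^{0,1/6}(B_{1/4})}\le C$.
\end{proposition}

\begin{proof}
For a matrix $A$, define
\[
\Phi(p,r,A)=\sqrt r+\frac1{|B_1|}\int_{B_1}F(\nabla v_{p,r}-A).
\]
We claim that there is $C_*$ with the following property. If $\theta\in(0,1/4)$, $|A|\le1$ and $\Phi=\Phi(p,r,A)$ is small enough (depending on $\theta$), then for some $A'$
\begin{equation}\label{decay}
|A'-A|^2\le C_*\Phi,\qquad\Phi(p,\theta r,A')\le(C_*\theta^2+\sqrt\theta)\,\Phi .
\end{equation}
It suffices to consider a sequence with $\eps_j^2=\Phi(p_j,r_j,A_j)\to0$ and $|A_j|\le1$, and to prove \eqref{decay} along a subsequence, with $C_*$ independent of $\theta$ and of the sequence.

\medskip\noindent\emph{(i) The linearized problem.}
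Write $v_j:=v_{p_j,r_j}=A_jX+b_j+w_j$, where $w_j$ has zero mean. We may assume that $A_j\to A$, and that $w_j/\eps_j\to\varphi$ weakly in $H^1(B_1)$ and strongly in $L^2$. The minors $\Lambda^2\nabla w_j/\eps_j$ are bounded in $L^2$ and tend to zero in $L^1$, so they tend to zero weakly in $L^2$. We have the identity
\begin{equation}\label{expand}
F(A+N)=F(A)+\bigl[DF(A)\cdot N+2\lambda\Lambda^2A\cdot\Lambda^2N\bigr]+F_A(N),
\end{equation}
where the bracket is a null Lagrangian and
\[
F_A(N)=|N|^2+\lambda|A\wedge N+\Lambda^2N|^2 .
\]
Since $\sqrt{r_j}\le\eps_j^2$, Lemma~\ref{almost}(ii) gives, for $\zeta\in C_c^\infty(B_1;\R^4)$,
\[
\int\nabla w_j\cdot\nabla\zeta+\lambda\bigl(A_j\wedge\nabla w_j+\Lambda^2\nabla w_j\bigr)\cdot\bigl((A_j+\nabla w_j)\wedge\nabla\zeta\bigr)=O(\eps_j^2).
\]
Dividing by $\eps_j$, we see that $\varphi$ is a critical point of $\int|\nabla\varphi|^2+\lambda|A\wedge\nabla\varphi|^2$. This functional is uniformly convex and has constant coefficients. Hence $\varphi$ is smooth, and $\|\varphi\|_{C^2(B_{1/2})}$ is bounded in terms of $\lambda$ only.

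\medskip\noindent\emph{(ii) Strong convergence.}
By Fubini's theorem there are radii $\rho_j\in(1/4,1/2)$, with $\rho_j\to\rho$, such that the restriction $f_j$ of $w_j-\eps_j\varphi$ to $\partial B_{\rho_j}$ satisfies $P\le C\eps_j^2$ and $\|f_j\|_{L^2}=o(\eps_j)$. We apply Proposition~\ref{cut} to $f_j$ with $T=\sqrt{\eps_j}$ and
\[
K=\{\xi\,:\ \dist(b_j+\xi,K_{r_j})\le C_1\}.
\]
If $C_1$ is large, this set contains the values of $f_j$, and also $0$ because $|f_j|\le1$ somewhere. By \eqref{cheb}, the expression in parentheses in \eqref{cost} is $o(\eps_j^2)$. Letting $h\to0$ slowly, we obtain maps $y_j$ with trace $f_j$ and $\FF(y_j,B_{\rho_j})=o(\eps_j^2)$.

By \eqref{range}, the competitor $A_jX+b_j+\eps_j\varphi+y_j$ stays at a bounded distance from $K_{r_j}$. Since $r_j\le\eps_j^4$, Lemma~\ref{almost}(i) and \eqref{expand} give
\begin{align*}
\int_{B_{\rho_j}}F_{A_j}(\nabla w_j)&\le\int_{B_{\rho_j}}F_{A_j}(\eps_j\nabla\varphi+\nabla y_j)+Cr_j\\
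&=\eps_j^2\int_{B_\rho}\bigl(|\nabla\varphi|^2+\lambda|A\wedge\nabla\varphi|^2\bigr)+o(\eps_j^2).
\end{align*}
Thus no norm is lost in the weak limit of $\eps_j^{-1}(\nabla w_j,\,A_j\wedge\nabla w_j+\Lambda^2\nabla w_j)$. It follows that $\nabla w_j/\eps_j\to\nabla\varphi$ and $\Lambda^2\nabla w_j/\eps_j\to0$ strongly in $L^2(B_{1/4})$. With $A_j'=A_j+\eps_j\nabla\varphi(0)$ we then have
\[
\frac1{\eps_j^2|B_\theta|}\int_{B_\theta}F(\nabla v_j-A_j')\ \longrightarrow\ \frac1{|B_\theta|}\int_{B_\theta}|\nabla\varphi-\nabla\varphi(0)|^2\le C\theta^2,
\]
which proves the claim.

\medskip\noindent\emph{(iii) Iteration.}
Fix $\theta$ so that $C_*\theta^2+\sqrt\theta\le\theta^{1/3}$. If $q\in Q(p,r/2)$, then $\Phi(q,r/4,0)\le C\sqrt{\eps_0}$. For small $\eps_0$ we can iterate \eqref{decay} indefinitely at $q$, because the increments of the matrices have sum less than $1$. Hence the mean square oscillation of $\nabla v_{p,r}$ on small balls of radius $t$ centered in $B_{1/2}$ is at most $Ct^{1/3}$, and Campanato's criterion gives the H\"older bound.

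In a chart of $S^3$, $u$ is now a $C^{1,1/6}$ solution of the Euler--Lagrange system. This system is analytic, and it satisfies the strong Legendre--Hadamard condition by \eqref{expand}. Therefore $u$ is analytic \cite{morrey}.
\end{proof}

The next lemma, a variant of Kato's inequality, controls the energy where $u$ is close to the vacuum.

\begin{lemma}\label{kato}
We have
\[
\int_{\{|u-1|\le s\}}F(du)\le Cs\quad\forall s>0,\qquad\int_{\{u\ne1\}}\frac{|\Lambda^2du|^2}{|u-1|}<\infty .
\]
\end{lemma}

\begin{proof}
Let $t$ be the geodesic distance from $1$ in $S^3$, and let $h$ be a smooth odd function vanishing on $[2,\infty)$. The flow of the smooth vector field $h(t)\partial_t$ fixes $1$, and composition with it preserves $\X$ and the degree. It stretches the radial direction at the rate $h'(t)$, and the orthogonal directions at the rate $h(t)\cot t$. Let $\vartheta_1,\vartheta_2,\vartheta_3$ be the components of $du$ in an orthonormal frame whose first vector is $\partial_t$ (recall that $du=0$ a.e. on $\{u=1\}$). Minimality gives
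\[
\int_\HH\bigl(h'(t)\,e_1+h(t)\cot t\;e_2\bigr)=0,
\]
where $t=t(u)$ and
\begin{align*}
e_1&=|\vartheta_1|^2+\lambda|\vartheta_1\wedge\vartheta_2|^2+\lambda|\vartheta_1\wedge\vartheta_3|^2,\\
e_2&=|\vartheta_2|^2+|\vartheta_3|^2+\lambda|\Lambda^2du|^2+\lambda|\vartheta_2\wedge\vartheta_3|^2 .
\end{align*}
Note that $F(du)\le e_1+e_2\le2F(du)$. For $s\le1$ take $h(t)=t(t^2+s^2)^{-1/2}$, multiplied by a fixed even cut-off equal to $1$ on $[0,1]$. The contribution of $\{t>1\}$ is bounded independently of $s$. On $\{t\le1\}$ both coefficients are nonnegative, and on $\{t\le s\}$ both are at least $c/s$. This proves the first estimate, which is obvious for $s$ bounded away from zero. The second follows from Fatou's lemma as $s\to0$.
\end{proof}

\begin{theorem}[Unique continuation]\label{ucp}
If $u$ is a Skyrmion, the set $Z=\{u=1\}$ has measure zero.
\end{theorem}

\begin{proof}
Otherwise, since $u$ is not constant, there is a Euclidean ball $U$, with compact closure in the half-space, in which both $Z$ and its complement have positive measure. We shall find a small ball with the same property in which $u$ is analytic, and this is impossible.

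\medskip\noindent\emph{(i) Choice of the balls.}
Let $W_r=(1+|u-1|/r)^{-3/2}$. As $r\to0$,
\begin{equation}\label{weighted}
\int_\HH W_rF(du)\le Cr,\qquad\int_\HH W_r|\Lambda^2du|^2=o(r).
\end{equation}
Both bounds come from Lemma~\ref{kato}: the first by summing over dyadic values of $|u-1|/r$, the second by dominated convergence.

Let $\theta_r(p)$ be the proportion of the Euclidean volume of $Q(p,r/16)$ occupied by $Z$. Then $\theta_r\to\mathbf 1_Z$ in $L^1(U)$, and $|\nabla\theta_r|\le C/r$ on $U$. The Poincar\'e inequality in $W^{1,1}(U)$, applied to the truncation of $\theta_r$ at the levels $1/4$ and $3/4$, shows that
\[
\bigl|\{p\in U\,:\ 1/4<\theta_r(p)<3/4\}\bigr|\ge cr
\]
for small $r$. Averaging over this set and using \eqref{weighted}, we find a point $p_r$ in it such that $v:=v_{p_r,r}$ satisfies
\begin{equation}\label{good}
\int_{B_1}\frac{F(\nabla v)}{(1+|v|)^{3/2}}\le C,\qquad\int_{B_1}\frac{|\Lambda^2\nabla v|^2}{(1+|v|)^{3/2}}\to0\quad\text{as }r\to0 .
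\end{equation}
The zero set of $v$ fills between $1/4$ and $3/4$ of $B_{1/16}$.

\medskip\noindent\emph{(ii) A uniform energy bound.}
Let $m(\rho)=\FF(v,B_\rho)$. The function $(1+|v|)^{1/4}$ equals $1$ on the zero set of $v$, so by \eqref{good} it is bounded in $H^1(B_1)$. Recall that $H^1$ of a two-sphere embeds in every $L^q$ with $q<\infty$. Hence there is a set $\mathcal R\subset(1/2,1)$ of measure at least $1/4$ such that
\[
\int_{\partial B_\rho}\Bigl(\frac{F(\nabla v)}{(1+|v|)^{3/2}}+(1+|v|)^{10}\Bigr)\le C\qquad\forall\rho\in\mathcal R .
\]
For $\rho\in\mathcal R$, $f=v|_{\partial B_\rho}$ and $T\ge1$, this bound and the Cauchy--Schwarz inequality give
\[
\|f\|_{L^2}\le C,\qquad\mu\le CT^{-4},\qquad T^2\int_{\{|f|\le2T\}}|\nabla f|^2\le CT^4 .
\]
Put $M=1+m'(\rho)\ge P$, and apply Proposition~\ref{cut} with $K=K_r$, $T=M^{1/8}$ and $h=\frac14M^{-1/4}$. We obtain a competitor $y$ with
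\[
\FF(y,B_\rho)\le CM^{3/4},\qquad\dist(y,K_r)\le CM^{1/8}.
\]
If $M\le r^{-4}$ and $r$ is small, Lemma~\ref{almost}(i) applies and yields
\begin{equation}\label{ode}
m(\rho)\le C\bigl(1+m'(\rho)\bigr)^{3/4}.
\end{equation}
If $M>r^{-4}$, then \eqref{ode} also holds, because $m(\rho)\le Cr^{-3}$ by \eqref{scaling}. Consequently, either $m(1/2)\le C$, or $m'\ge c\,m^{4/3}$ a.e. on $\mathcal R$. In the latter case, integrating $m'm^{-4/3}$ over $\mathcal R$ gives $3\,m(1/2)^{-1/3}\ge c/4$. In both cases
\begin{equation}\label{bounded}
\FF(v,B_{1/2})\le C .
\end{equation}

\medskip\noindent\emph{(iii) The limit is zero.}
Along a sequence $r\to0$, $v$ converges to some $v_0$ weakly in $H^1(B_{1/2})$, strongly in $L^2$ and a.e. The limit vanishes on a set of positive measure. Let $\zeta\in C_c^\infty(B_{1/2};\R^4)$, and let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We use Lemma~\ref{almost}(ii) with the test field $\zeta(X)\chi(|v|/T)$, for fixed $T$.

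Since $|DF(A)\cdot(NA)|\le C|N|F(A)$ for every $4\times4$ matrix $N$, the term in which $\chi$ is differentiated is at most $C/T$ by \eqref{bounded}, with $C$ independent of $T$. In the other term, the quartic part of $F$ contributes at most
\[
C\|\nabla v\|_{L^2(B_{1/2})}\,\|\Lambda^2\nabla v\|_{L^2(\{|v|\le2T\})},
\]
which tends to zero by \eqref{good}. Therefore
\[
\Bigl|\int\chi(|v_0|/T)\,\nabla v_0\cdot\nabla\zeta\Bigr|\le\frac CT .
\]
Letting $T\to\infty$ we see that $v_0$ is harmonic, and hence $v_0\equiv0$.

\medskip\noindent\emph{(iv) Conclusion.}
We can now choose $\rho\in(1/4,1/2)$, depending on $r$, so that $f=v|_{\partial B_\rho}$ satisfies $P\le C$ and $\|f\|_{L^2}\to0$. Take $T=\|f\|_{L^2}^{1/2}+r$, so that $T\to0$ and $\mu\to0$ by \eqref{cheb}, and let $h\to0$ slowly. Proposition~\ref{cut} and Lemma~\ref{almost}(i) give $\FF(v,B_{1/4})\to0$. By Proposition~\ref{epsreg}, applied with the radius $r/4$, $v$ is analytic in $B_{1/16}$ for small $r$. This contradicts the last sentence of (i).
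\end{proof}

\section{The tail of a minimizer}

We now describe a Skyrmion near the sphere at infinity $\partial\HH$. Let $\varrho(x)=\dist(o,x)$, and for $\omega\in\partial\HH$ let
\[
b_\omega(y)=\lim_{x\to\omega}\bigl(\dist(x,y)-\varrho(x)\bigr)
\]
be the Busemann function. We identify the imaginary quaternions with $\R^3$.

\begin{theorem}\label{tail}
Let $u$ be a Skyrmion. There is a smooth map $w:\HH\to\R^3$ such that $u=(1+w)/|1+w|$ outside a compact set, and
\begin{equation}\label{wdecay}
|w|+|dw|\le Ce^{-2\varrho},\qquad|\Delta w|\le Ce^{-5\varrho}.
\end{equation}
For every $\omega\in\partial\HH$,
\begin{equation}\label{profile}
a_u(\omega):=\lim_{x\to\omega}e^{2\varrho(x)}w(x)=-\frac1{2\pi}\int_\HH e^{-2b_\omega}\Delta w .
\end{equation}
The function $a_u$ does not vanish identically on any nonempty open subset of $\partial\HH$.
\end{theorem}

\begin{proof}
\emph{(i) A scalar equation.}
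Since $E(u)<\infty$, Proposition~\ref{epsreg} applies with $r=\eps_0$ at every point outside a compact set. There, by elliptic regularity, all the derivatives of $u$ are bounded. As $u-1\in L^2$, it follows that $u-1$ and its derivatives tend to zero at infinity.

Let $u_0$ be the real part of $u$, and set $w=(u-u_0)/u_0$ near infinity. The Euler--Lagrange equation says that the vector with components $\dv(M\nabla u_a)$, $0\le a\le3$, is parallel to $u$, where
\[
M=(1+\lambda|du|^2)\,\mathrm{Id}-\lambda\,du^*du .
\]
Hence $\dv\bigl(M(u_0\nabla u_a-u_a\nabla u_0)\bigr)=0$, that is,
\begin{equation}\label{scalar}
\dv(u_0^2M\nabla w)=0 .
\end{equation}
We regard \eqref{scalar} as a linear equation for each component of $w$. It has no zero order term, and its coefficients tend to those of $\Delta$ at infinity. Let $w^*(x)$ be the supremum of $|w|$ on the unit ball centered at $x$. Schauder estimates give the first of the following inequalities, and expanding \eqref{scalar} then gives the second:
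\begin{equation}\label{schauder}
|dw|+|\nabla^2w|\le Cw^*,\qquad|\Delta w|\le C(w^*)^2|dw| .
\end{equation}

\medskip\noindent\emph{(ii) Decay.}
For $0<\beta<2$,
\[
\Delta e^{-\beta\varrho}=(\beta^2-2\beta\coth\varrho)e^{-\beta\varrho}\le-\beta(2-\beta)e^{-\beta\varrho}.
\]
Thus $e^{-5\varrho/3}$ is a supersolution of \eqref{scalar} near infinity, and the maximum principle gives $|w|\le Ce^{-5\varrho/3}$. By \eqref{schauder}, $|\Delta w|\le Ce^{-5\varrho}$. We extend $w$ smoothly to $\HH$, and consider the Green potential
\[
-\frac1{2\pi}\int_\HH\frac{\Delta w(y)}{e^{2\dist(x,y)}-1}\,dy .
\]
The region $\dist(x,y)\le1$ contributes $O(e^{-5\varrho(x)})$. In the remaining region the integrand, multiplied by $e^{2\varrho(x)}$, is bounded by the integrable function $Ce^{-3\varrho(y)}$. So the potential is $O(e^{-2\varrho})$, and it coincides with $w$ by the maximum principle. This proves \eqref{wdecay}, and \eqref{profile} follows by dominated convergence.

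\medskip\noindent\emph{(iii) The profile does not vanish.}
Assume that $a_u=0$ on an open set. We choose half-space coordinates $(x',x_3)$ in which this set contains the origin. Near the origin, $e^{-\varrho}$ is comparable to $x_3$. Following a classical device of axially symmetric potential theory, we define near the origin of $\R^6$
\[
\psi(x',Y)=|Y|^{-2}\,w(x',|Y|),\qquad x'\in\R^2,\ Y\in\R^4 .
\]
By our assumption, $\psi$ extends continuously by zero to $\Pi=\{Y=0\}$. Since $\Delta_\HH=x_3^2\Delta_{\R^3}-x_3\partial_3$, we have $\Delta_\HH w=|Y|^4\Delta_{\R^6}\psi$. Then \eqref{schauder} and \eqref{wdecay} give, off $\Pi$,
\begin{equation}\label{ineq}
|\Delta_{\R^6}\psi|\le C|dw|\le C\bigl(|\psi|+|\nabla\psi|\bigr),
\end{equation}
where $|dw|$ is the hyperbolic norm. In particular $\Delta\psi$ is bounded. As $\Pi$ has codimension $4$, it is removable, and $\psi\in W^{2,q}_{\rm loc}$ for every $q<\infty$.

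Suppose that $\psi=O(|Y|^n)$ locally, for an integer $n\ge0$. By \eqref{schauder} and the first inequality in \eqref{ineq}, $\Delta\psi=O(|Y|^{n+2})$. Expanding the Newtonian potential at a point $P\in\Pi$, we get
\[
\psi(X)=q_P(X)+O\bigl(|X-P|^{n+5/2}\bigr),
\]
locally uniformly in $P$, where $q_P$ is a harmonic polynomial of degree at most $n+2$. This polynomial is uniquely determined. Like $\psi$, it is therefore invariant under the orthogonal transformations of $Y$, and it vanishes on $\Pi$. If it were not zero, its part of lowest degree in $Y$ would be $|Y|^{2j}q(x')$ with $j\ge1$ and $q\ne0$. The part of lowest degree in $Y$ of $\Delta q_P$ would then be $2j(2j+2)|Y|^{2j-2}q(x')\ne0$. Hence $q_P=0$, and $\psi=O(|Y|^{n+2})$ locally.

By induction, $\psi$ vanishes to infinite order at the origin. By Aronszajn's theorem \cite{aronszajn}, a (vector valued) solution of $|\Delta\psi|\le C(|\psi|+|\nabla\psi|)$ with a zero of infinite order vanishes near that point. Thus $u=1$ on an open set, contrary to Theorem~\ref{ucp}.
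\end{proof}

\section{Attraction and existence results}

In this section we compute the interaction of two distant Skyrmions, and deduce the main theorem. Let $\gamma$ be a unit speed geodesic with $\gamma(0)=o$ and endpoints $\omega_\pm=\gamma(\pm\infty)$. Let $\tau_R$ be the translation along $\gamma$ that sends $o$ to $\gamma(R)$.

\begin{proposition}\label{attraction}
Let $u,v$ be Skyrmions, and let $v_R=v\circ\tau_R^{-1}$. For large $R$, the quaternionic product $uv_R$ belongs to $\X$ and has degree $\deg u+\deg v$. Moreover, as $R\to\infty$,
\[
E(uv_R)=E(u)+E(v)-4\pi\,a_u(\omega_+)\cdot a_v(\omega_-)\,e^{-2R}+o(e^{-2R}).
\]
\end{proposition}

\begin{proof}
Let $w_1$ be the map associated with $u$ by Theorem~\ref{tail}, and let $w_2$ be the translate of the one associated with $v$. Let $\varrho_1,\varrho_2$ be the distances from $o$ and $\gamma(R)$. The plane $\Gamma=\{\varrho_1=\varrho_2\}$ bounds two half-spaces $H_1\ni o$ and $H_2$. We denote by $\nu$ its unit normal pointing into $H_2$.

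Let $s$ be the distance of a point from $\gamma$, and let $\gamma(t)$ be its projection on $\gamma$. Then $\cosh\varrho_1=\cosh t\cosh s$ and $\cosh\varrho_2=\cosh(R-t)\cosh s$. The volume element is $2\pi\sinh s\cosh s\,ds\,dt$, and $H_1=\{t<R/2\}$. Therefore
\begin{equation}\label{errors}
\int_{H_1}e^{-2\varrho_1-4\varrho_2}+\int_\Gamma e^{-6\varrho_1}\le Ce^{-3R}.
\end{equation}

Consider the $\R^3$-valued forms $\alpha=u^{-1}du$ and $\beta=dv_R\,v_R^{-1}$. Since $d(uv_R)=u(\alpha+\beta)v_R$, the energy density of $uv_R$ is $F(\alpha+\beta)$. The current $J=\frac12DF(\alpha)$ is locally integrable. The variations $u\exp(\eps\zeta)$, with $\zeta\in C_c^\infty(\HH;\R^3)$, show that $\dv J=0$ in the sense of distributions. Outside a compact set $J$ is smooth, and both $\alpha$ and $J$ are equal to $dw_1+O(e^{-4\varrho_1})$.

On $H_1$, for large $R$, we have $\beta=dw_2+O(e^{-4\varrho_2})$. By \eqref{expand},
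\[
F(\alpha+\beta)-F(\alpha)-F(\beta)=2J\cdot dw_2+O\bigl((|J|+|\alpha|+|\alpha|^2)\,e^{-4\varrho_2}\bigr).
\]
The integral of the error is $O(e^{-4R})$ on a fixed compact set, and $O(e^{-3R})$ on the rest of $H_1$ by \eqref{errors}. We integrate the main term by parts. There is no contribution from infinity, by \eqref{wdecay}, and using \eqref{errors} again we find
\[
\int_{H_1}\bigl(F(\alpha+\beta)-F(\alpha)-F(\beta)\bigr)=2\int_\Gamma w_2\cdot\partial_\nu w_1+O(e^{-3R}).
\]
The same argument applies on $H_2$, with the two maps exchanged and with the variations $\exp(\eps\zeta)v_R$. Hence $uv_R\in\X$ and, by Green's formula,
\begin{align*}
E(uv_R)-E(u)-E(v)&=2\int_\Gamma\bigl(w_2\cdot\partial_\nu w_1-w_1\cdot\partial_\nu w_2\bigr)+O(e^{-3R})\\
&=2\int_{H_1}\bigl(w_2\cdot\Delta w_1-w_1\cdot\Delta w_2\bigr)+O(e^{-3R}).
\end{align*}
The integral of $w_1\cdot\Delta w_2$ is $O(e^{-3R})$, by \eqref{wdecay} and \eqref{errors}. For fixed $x$ we have $\tau_R^{-1}x\to\omega_-$ and $\varrho_2(x)-R\to b_{\omega_+}(x)$, so that
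\[
e^{2R}w_2(x)\to a_v(\omega_-)\,e^{-2b_{\omega_+}(x)},\qquad e^{2R}|w_2|\le Ce^{2\varrho_1}.
\]
By dominated convergence and \eqref{profile},
\[
e^{2R}\int_{H_1}w_2\cdot\Delta w_1\ \longrightarrow\ -2\pi\,a_u(\omega_+)\cdot a_v(\omega_-),
\]
which gives the expansion of the energy. Finally,
\[
|\deg(uv_R)-\deg u-\deg v|\le C\int_\HH\bigl(|\Lambda^2\alpha||\beta|+|\alpha||\Lambda^2\beta|\bigr).
\]
The right hand side tends to zero, because $|\beta|$ and $|\Lambda^2\beta|$ tend to zero weakly in $L^2$. The left hand side is an integer, so it vanishes for large $R$.
\end{proof}

\begin{corollary}\label{strict}
If $k,l\neq0$ and both $I_k$ and $I_l$ are attained, then $I_{k+l}<I_k+I_l$.
\end{corollary}

\begin{proof}
Let $u,v$ be Skyrmions of degrees $k,l$. By Theorem~\ref{tail}, after rotating each of them around $o$ we have $a_u(\omega_+)\ne0$ and $a_v(\omega_-)\ne0$. Replacing $v$ with $qvq^{-1}$, for a constant $q\in S^3$, preserves the energy and the degree and applies an arbitrary rotation to the values of $a_v$. We can thus make $a_u(\omega_+)\cdot a_v(\omega_-)>0$, and apply Proposition~\ref{attraction}.
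\end{proof}

\begin{theorem}\label{main}
For every $\lambda>0$ and every $k\in\Z$ the infimum $I_k$ is attained, and the inequalities \eqref{binding} hold. Moreover, if $\{u_n\}$ is a minimizing sequence for $I_k$ then, up to a subsequence and to orientation preserving isometries of $\HH$, there is a minimizer $u$ such that $u_n-u\to0$ in $H^1$ and $\Lambda^2du_n\to\Lambda^2du$ in $L^2$.
\end{theorem}

\begin{proof}
The case $k=0$ is trivial. Let $\{u_n\}$ be a minimizing sequence of degree $k\ne0$, so that $u_n-1$ is bounded in $H^1$.

\medskip\noindent\emph{(i) A nonconstant limit.}
We use \eqref{degformula} with a function $\phi\ge0$ supported in $\{|\xi-1|>1\}$. Since $\det du_n$ is bounded in $L^{4/3}$,
\[
|k|\le C\,\bigl|\{|u_n-1|>1\}\bigr|^{1/4}\le C\|u_n-1\|_{L^4}.
\]
Cover $\HH$ by unit balls $U_i$ with bounded overlap. The Sobolev inequality on each ball gives
\[
\|u_n-1\|_{L^4}^4\le C\|u_n-1\|_{H^1}^2\,\sup_i\|u_n-1\|_{L^4(U_i)}^2 .
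\]
After composing with isometries, we therefore have $\|u_n-1\|_{L^4(\BB_1)}\ge c>0$. Along a subsequence, $u_n-1\rightharpoonup u-1$ in $H^1$ and $u_n\to u$ in $L^4_{\rm loc}$, where $u\not\equiv1$. By the weak continuity of minors \cite{ball}, $\Lambda^2du_n\rightharpoonup\Lambda^2du$ in $L^2$ and $\det du_n\rightharpoonup\det du$ in $L^{4/3}$. In particular $u\in\X$ and $E(u)>0$. Let $j=\deg u$.

\medskip\noindent\emph{(ii) Splitting.}
Fix $\delta<c_\lambda/4$, let $\eta$ be given by Corollary~\ref{shell}, and take $R\ge1$ such that $E(u,\HH\setminus\BB_R)\le\delta$. By Fubini's theorem there are radii $R_n\in[R,R+C/\eta]$ for which the corollary applies to the trace of $u_n$. We may assume that $R_n$ converges. Let $\tilde u_n$ be equal to $u_n$ outside $\BB_{R_n}$, to the extension given by the corollary in the inner shell, and to $1$ in $\BB_{R_n-1/2}$. By \eqref{faddeev} and the weak convergence of the determinants,
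\[
\limsup_n|\deg\tilde u_n-(k-j)|\le2\delta/c_\lambda<1 .
\]
So $\deg\tilde u_n=k-j$ for large $n$, and
\[
E(u_n)\ge E(u_n,\BB_R)+E(\tilde u_n)-\delta\ge E(u_n,\BB_R)+I_{k-j}-\delta .
\]
Letting $n\to\infty$ and then $\delta\to0$, we obtain $I_k\ge E(u)+I_{k-j}$. On the other hand, $I_k\le I_j+I_{k-j}$ by Lemma~\ref{degree}. Hence
\begin{equation}\label{split}
E(u)=I_j,\qquad I_k=I_j+I_{k-j},
\end{equation}
and $j\ne0$ because $E(u)>0=I_0$.

\medskip\noindent\emph{(iii) Conclusion.}
Suppose that some level is not attained. Since $I_k\ge c_\lambda|k|$, we can choose the lowest such level, and call it $I_k$. In \eqref{split} we then have $j\ne k$, because $I_j$ is attained. Also $I_{k-j}<I_k$, so $I_{k-j}$ is attained as well. Corollary~\ref{strict} gives $I_k<I_j+I_{k-j}$, which contradicts \eqref{split}.

Thus every level is attained, and \eqref{binding} follows from Corollary~\ref{strict}. For an arbitrary minimizing sequence, \eqref{split} now forces $j=k$ and $E(u)=\lim_nE(u_n)$. Hence the weak convergence of $du_n$ and $\Lambda^2du_n$ in $L^2$ is strong, and $u_n-u\to0$ in $H^1$ by the Poincar\'e inequality on $\HH$.
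\end{proof}

\begin{remark}\label{flat}
Theorem~\ref{main} holds for arbitrarily small negative curvature, but our estimates are not uniform as the curvature tends to zero. In $\R^3$, two multipoles of orders $\ell\le\ell'$ have a linear interaction of order $R^{-\ell-\ell'-1}$, while the quartic cross terms are of order $R^{-2\ell-4}$. The former dominates only if $\ell'\le\ell+2$, which is the restriction in \cite{mss}. The common decay rate in \eqref{wdecay} is what removes it on $\HH$. We do not know whether the energy \eqref{energy} has minimizers of every degree in Euclidean space.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{aronszajn} N.~Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, \emph{J. Math. Pures Appl.} 36 (1957), 235--249.

\bibitem{as} M.~Atiyah, P.~Sutcliffe, Skyrmions, instantons, mass and curvature, \emph{Phys. Lett. B} 605 (2005), 106--114.

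\bibitem{ak} D.~Auckly, L.~Kapitanski, Holonomy and Skyrme's model, \emph{Comm. Math. Phys.} 240 (2003), 97--122.

\bibitem{balacheff} F.~Balacheff, Measurements of Riemannian two-disks and two-spheres, \emph{Pacific J. Math.} 275 (2015), 167--181.

\bibitem{ball} J.~M.~Ball, Convexity conditions and existence theorems in nonlinear elasticity, \emph{Arch. Rational Mech. Anal.} 63 (1977), 337--403.

\bibitem{esteban} M.~J.~Esteban, A direct variational approach to Skyrme's model for meson fields, \emph{Comm. Math. Phys.} 105 (1986), 571--591; erratum, arXiv:math-ph/0401042.

\bibitem{em} M.~J.~Esteban, S.~M\"uller, Sobolev maps with integer degree and applications to Skyrme's problem, \emph{Proc. Roy. Soc. London A} 436 (1992), 197--201.

\bibitem{eg} L.~C.~Evans, R.~F.~Gariepy, Blowup, compactness and partial regularity in the calculus of variations, \emph{Indiana Univ. Math. J.} 36 (1987), 361--371.

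\bibitem{fh} N.~Fusco, J.~E.~Hutchinson, Partial regularity in problems motivated by nonlinear elasticity, \emph{SIAM J. Math. Anal.} 22 (1991), 1516--1551.

\bibitem{gromov} M.~Gromov, Filling Riemannian manifolds, \emph{J. Differential Geom.} 18 (1983), 1--147.

\bibitem{ly} F.~Lin, Y.~Yang, Existence of energy minimizers as stable knotted solitons in the Faddeev model, \emph{Comm. Math. Phys.} 249 (2004), 273--303.

\bibitem{lions} P.-L.~Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, part 1, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984), 109--145.

\bibitem{luckhaus} S.~Luckhaus, Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold, \emph{Indiana Univ. Math. J.} 37 (1988), 349--367.

\bibitem{ms} N.~S.~Manton, T.~M.~Samols, Skyrmions on $S^3$ and $H^3$ from instantons, \emph{J. Phys. A} 23 (1990), 3749--3759.

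\bibitem{mss} N.~S.~Manton, B.~J.~Schroers, M.~A.~Singer, The interaction energy of well-separated Skyrme solitons, \emph{Comm. Math. Phys.} 245 (2004), 123--147.

\bibitem{mazzeo} R.~Mazzeo, Unique continuation at infinity and embedded eigenvalues for asymptotically hyperbolic manifolds, \emph{Amer. J. Math.} 113 (1991), 25--45.

\bibitem{morrey} C.~B.~Morrey, On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations, I, \emph{Amer. J. Math.} 80 (1958), 198--218.

\bibitem{su} R.~Schoen, K.~Uhlenbeck, Boundary regularity and the Dirichlet problem for harmonic maps, \emph{J. Differential Geom.} 18 (1983), 253--268.

\bibitem{schroers} B.~J.~Schroers, On the existence of minima in the Skyrme model, arXiv:hep-th/0212076.

\bibitem{skyrme} T.~H.~R.~Skyrme, A non-linear field theory, \emph{Proc. Roy. Soc. London A} 260 (1961), 127--138.

\bibitem{winyard} T.~Winyard, Hyperbolic Skyrmions, arXiv:1503.08522.

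\end{thebibliography}

\end{document}
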